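\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The exact slope of the critical threshold]{The exact slope of the critical threshold in the loop $O(n)$ model at small $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_c(n)$ be the supremum of the edge weights for which the loop length in the loop $O(n)$ model has an exponential moment, uniformly over all finite domains. Taggi proved that $\lambda_c(n)\geq 1/\mu+c_0n+O(n^2)$ for some $c_0>0$, where $\mu$ is the connective constant. We find the optimal constant on the hexagonal lattice: for some $c>0$,
\[
\lambda_c(n)=\frac1\mu+\frac{n}{4\sqrt2\,\mu^3}+O(n^{1+c})\qquad\text{as } n\downarrow0 .
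\]
Thus the threshold is tangent at $n=0$ to the curve $1/\sqrt{2+\sqrt{2-n}}$ predicted by Nienhuis. We also show that this curve bounds $\lambda_c(n)$ from above for every $n\in(0,2]$. The lower bound uses recent estimates for the critical self-avoiding walk.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb H$ be the hexagonal lattice. A \emph{domain} is a finite set of vertices $G$, which we identify with the subgraph it induces. A configuration $\kappa$ in $G$ is a family of vertex-disjoint cycles of $G$, called loops. Write $|\kappa|$ for their total length and $\#\kappa$ for their number. For $\lambda,n>0$, the loop $O(n)$ model is the probability measure
\[
\mathbb P_{G,\lambda,n}(\kappa)=\frac{\lambda^{|\kappa|}n^{\#\kappa}}{Z(G)},\qquad Z(G)=\sum_\kappa\lambda^{|\kappa|}n^{\#\kappa}.
\]

The model goes back to \cite{DMNS}; see \cite{PS} for a survey. Nienhuis \cite{Nienhuis} predicted that, for $n\in[0,2]$, the transition from short to long loops takes place at
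\[
x_n:=\frac1{\sqrt{2+\sqrt{2-n}}}.
\]
This is classical for $n=1$, the Ising model. For $n=0$, the self-avoiding walk, it is the theorem of Duminil-Copin and Smirnov \cite{DS} that the connective constant of $\mathbb H$ is $\mu=\sqrt{2+\sqrt2}$. For $n\in[1,2]$, there are large loops at $\lambda=x_n$ \cite{DGPS} and for $\lambda\in[1/\sqrt2,1]$ \cite{GHZ}. Exponential decay holds for all $\lambda$ when $n$ is large \cite{DPSS}, and for $\lambda<1/\sqrt3+\varepsilon(n)$ when $n>1$ \cite{GM}. These results do not cover $n\in(0,1)$. In that range the best lower bound on the threshold that we know of is due to Taggi \cite{Taggi}, and we use his definitions.

Let $|\mathcal P_v|$ be the length of the loop through $v$, or zero if there is none, and put
\begin{gather*}
\mathcal L(\delta,\lambda,n):=\sup_{G}\,\sup_{v\in G}\,\mathbb E_{G,\lambda,n}\big(e^{\delta|\mathcal P_v|}\big),\\
\lambda_c(n):=\sup\{\lambda:\ \mathcal L(\delta,\lambda,n)<\infty\text{ for some }\delta>0\}.
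\end{gather*}
The first supremum is over all domains, simply connected or not. Taggi proved, on $\mathbb H$ and on $\mathbb Z^d$, that $\lambda_c(n)>1/\mu$ and that $\lambda_c(n)\ge1/\mu+c_0n+O(n^2)$. His constant $c_0>0$ comes from Kesten's pattern theorem and is not explicit. We show that on $\mathbb H$ the shift is indeed of linear order, and we compute its coefficient.

\begin{theorem}\label{theo:1}
On the hexagonal lattice, there are $c,n_0>0$ such that
\begin{align}
\lambda_c(n)&\le x_n &&\text{for all } n\in(0,2],\label{eq:upper}\\
\lambda_c(n)&\ge x_n-n^{1+c} &&\text{for all } n\in(0,n_0).\label{eq:lower}
\end{align}
In particular, taking $c\le1$,
\[
\lambda_c(n)=\frac1\mu+\frac{n}{4\sqrt2\,\mu^3}+O(n^{1+c})\qquad\text{as }n\downarrow0.
\]
\end{theorem}

We also observe that uniform exponential moments exist at \emph{every} $\lambda<\lambda_c(n)$, and that $\lambda_c$ is non-decreasing (Lemma \ref{lemma:monotone}). For $n\in[1,2]$, the absence of exponential decay at $x_n$ is due to \cite{DGPS}, so the main new case of \eqref{eq:upper} is $n<1$. The proof of \eqref{eq:upper} is self-contained. The proof of \eqref{eq:lower} uses three estimates on the critical self-avoiding walk from the preprints \cite{OAImass,OAIpolygon}, stated in Theorem \ref{theo:SAW}.

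As in \cite{Taggi}, the shift arises because a long loop excludes the small loops which would intersect it. To evaluate this cost exactly we use three ingredients. The first is the parafermionic identity started from an inner vertex. At $\lambda=x_n$ it gives an inequality with a gain of a factor $n$, and by iterating it we control the long loops in domains of diameter about $n^{-4/5}$. This bounds from below the cost paid by walks crossing such a domain, with the right constant. The second is a decomposition of an arbitrary walk into such crossings. The third is a rerouting argument, which shows that a walk cannot escape the cost by staying close to holes of the domain or to its own past.

The natural conjecture is that $\lambda_c(n)=x_n$ on $(0,2]$. We do not prove this equality, even for small $n$, and our exponent $c$ is not explicit. Note also that \eqref{eq:upper} concerns decay which is uniform over all domains. It does not assert that infinite-volume measures have macroscopic loops when $\lambda>x_n$.

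In Section \ref{sect:SAW} we fix the notation and state the estimates on self-avoiding walks. Section \ref{sect:para} treats the parafermionic identity. Sections \ref{sect:upper} and \ref{sect:lower} contain the proofs of \eqref{eq:upper} and \eqref{eq:lower}.

\section{Critical self-avoiding walks and polygons}\label{sect:SAW}

We draw $\mathbb H$ with edges of unit length, its vertices being the centres of the faces of a triangular lattice. Let $\mathcal E$ be the set of the six unit vectors parallel to edges of $\mathbb H$. For $e\in\mathcal E$, the height $\langle\cdot,e\rangle$ divides the vertices into \emph{levels}, and each edge joins two consecutive levels. The levels alternate between two types. On the first, each vertex $u$ has exactly one higher neighbour, $u+e$. On the second, each vertex $u$ has exactly one lower neighbour, $u-e$.

A \emph{walk} is always finite and self-avoiding, and a \emph{polygon} is a cycle of $\mathbb H$. The length $|\cdot|$ of either is its number of vertices. In set operations we identify them with their vertex sets. Put
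\[
x:=x_0=\frac1\mu,\qquad s:=\frac1{4\sqrt2\,\mu^2},\qquad\text{so that}\qquad x_n=x\,e^{sn+O(n^2)}.
\]
The \emph{mass} of a family of walks or polygons is the sum of $x^{|\cdot|}$ over the family. The letter $C$ denotes a positive constant whose value may change.

\begin{theorem}[OpenAI, 2026]\label{theo:SAW}
Fix a vertex $o$.
\begin{enumerate}[(a)]
\item There is $C_0>0$ such that, for all $N\ge2$, the walks from $o$ of length at most $N$ have mass at most $N^{C_0}$.
\item For all $\delta,k>0$ and all large $N$, the walks from $o$ of length $N$ whose diameter is not in $[N^{3/4-\delta},N^{3/4+\delta}]$ have mass at most $N^{-k}$.
\item The polygons through $o$ have finite mass $\Theta$. For all large $R$, those of length greater than $R$ have mass at most $R^{-1/3}$.
\end{enumerate}
\end{theorem}

Part (a) follows from the proposition ``Full-box susceptibility'' of \cite[Section 3]{OAImass}, which bounds the mass of the walks confined to a box by a power of its side. Part (b) is the diameter estimate of \cite[Theorem 1.1]{OAImass}, stated there for the uniform measure, combined with (a). Part (c) follows from \cite[Theorem 1.1 and Corollary 1.2]{OAIpolygon}, which give $\sum_{|\ell|\ge R}|\ell|x^{|\ell|}=R^{-1/2+o(1)}$ for polygons counted up to translation.

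For a finite set of vertices $S$, let $m(S)$ be the mass of the polygons of $\mathbb H$ which meet $S$. The function $m$ is increasing and subadditive, and $m(S)\le\Theta|S|$.

\section{The parafermionic identity}\label{sect:para}

In this section $n\in(0,2]$ and $\lambda=x_n$. There is $\alpha\in(\pi/8,\pi/4]$ such that
\[
n=-2\cos4\alpha,\qquad 2\lambda\cos\alpha=1,
\]
and $n\le1$ if and only if $\alpha\le\pi/6$.

A \emph{leg} of a domain $G$ is an edge with exactly one endpoint in $G$, and $\partial G$ is the set of legs. A \emph{path} is a walk together with an edge entering its first vertex and an edge leaving its last vertex, without backtracking. A single directed edge counts as a path of length zero. A path $\gamma$ turns by $\pm\pi/3$ at each of its vertices, and $t(\gamma)$ denotes the number of left turns minus the number of right turns.

When no polygon of $G$ surrounds $a$, the next lemma is the boundary identity for Smirnov's observable \cite{Smirnov,DS,BBGDG}. We keep track of the extra term which appears otherwise.

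\begin{lemma}\label{lemma:identity}
For every domain $G$ and every $a\in\partial G$,
\[
\sum_{\gamma}\lambda^{|\gamma|}e^{i\alpha t(\gamma)}Z(G\setminus\gamma)
=Z(G)+(1-n)(2+n)\sum_{(\gamma,\ell)}\lambda^{|\gamma|+|\ell|}e^{i\alpha t(\gamma)}Z\big(G\setminus(\gamma\cup\ell)\big).
\]
All paths enter $G$ through $a$ and have their vertices in $G$. On the left, $\gamma$ leaves $G$ through another leg. On the right, $\ell\subset G$ is a polygon surrounding the midpoint of $a$, and $\gamma$ is a path disjoint from $\ell$ whose last edge points to a vertex of $\ell$.
\end{lemma}

\begin{proof}
Write $F(\gamma)=\lambda^{|\gamma|}e^{i\alpha t(\gamma)}Z(G\setminus\gamma)$, and write $F(\gamma,\ell)$ for the summand on the right. Suppose that the last edge of $\gamma$ points to a vertex $v\in G\setminus\gamma$, and let $\gamma_\pm$ be the two extensions of $\gamma$ through $v$. Split $Z(G\setminus\gamma)$ according to the loop through $v$. Since $2\lambda\cos\alpha=1$,
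\[
F(\gamma)=F(\gamma_+)+F(\gamma_-)+n\sum_{\ell\,:\,v\in\ell\subset G\setminus\gamma}F(\gamma,\ell).
\]
Start from the path of length zero, for which $F=Z(G)$, and iterate until each remaining path points either out of $G$ or to one of its own vertices.

A path of the latter kind consists of a path $\gamma$ followed by a polygon $\ell$, traversed in one of two directions. An anticlockwise polygon has total turning $6$, and entering it by the third edge at a vertex reverses the turn at that vertex. So the two directions add $\pm4$ to $t(\gamma)$ if $\gamma$ is outside $\ell$, and $\pm8$ if it is inside. The total coefficient of $F(\gamma,\ell)$ is therefore $n+2\cos4\alpha=0$ in the first case, and $n+2\cos8\alpha=(n-1)(n+2)$ in the second.
\end{proof}

\begin{definition}
A domain $D$ is \emph{convex} if the triangles centred at its vertices form a convex set. A \emph{chord} of $D$ is a path in $D$ from one leg to another.
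\end{definition}

Closing a chord along the boundary shows that $|t(\gamma)|\le3$. No polygon of $D$ surrounds a leg of $D$, so Lemma \ref{lemma:identity} gives
\begin{equation}\label{eq:ward}
\sum_{\gamma\text{ chord}}\cos(\alpha t(\gamma))\,\lambda^{|\gamma|}Z(D\setminus\gamma)=|\partial D|\,Z(D).
\end{equation}
For $n\le1$ the cosines are non-negative. We may then define a probability measure on the pairs formed by a chord $\gamma$ and a configuration $\kappa$ in $D\setminus\gamma$ by
\[
\mathbb Q_D(\gamma,\kappa):=\frac{\cos(\alpha t(\gamma))\,\lambda^{|\gamma|+|\kappa|}n^{\#\kappa}}{|\partial D|\,Z(D)}.
\]
A vertex is \emph{occupied} if it lies on a loop or on the chord. For $v\in G$, let
\[
\Phi_v(G):=\sum_\gamma\cos(\alpha t(\gamma))\,\lambda^{|\gamma|}Z\big(G\setminus(\gamma\cup v)\big).
\]
Here $\gamma$ runs over the paths in $G\setminus v$, possibly of length zero, whose first edge leaves $v$ and whose last edge leaves $G$.

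At $n=0$, chords through a given edge were compared with nested polygons in \cite[Section 2.2]{OAImass}. The following lemma rests on a related expansion for $n>0$.

\begin{lemma}\label{lemma:occupied}
Let $n\in(0,1]$, let $D$ be convex and let $v\in D$. Then $\Phi_v(D)\ge3Z(D\setminus v)$, and
\begin{equation}\label{eq:occupied}
\mathbb P_{D,x_n,n}(v\text{ is occupied})\le n\,|\partial D|\;\mathbb Q_D(v\text{ is occupied}).
\end{equation}
\end{lemma}

\begin{proof}
Let $I(\ell)$ be the set of vertices strictly inside a polygon $\ell$. Say that $G$ has no holes if $I(\ell)\subset G$ for every polygon $\ell\subset G$. Convex domains and the sets $I(\ell)$ have no holes.

For such a $G\ni v$, apply Lemma \ref{lemma:identity} in $G\setminus v$ to the three edges at $v$, add, and take real parts. An edge at $v$ which is a leg of $G$ simply contributes $Z(G\setminus v)$ to both sides. A path returning to $v$ forms a polygon $\ell\ni v$ and has turning $\pm t_\ell$, where $t_\ell\in\{5,7\}$. Hence
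\begin{multline*}
\Phi_v(G)=3Z(G\setminus v)-\sum_{\ell\ni v}2\cos(\alpha t_\ell)\,\lambda^{|\ell|-1}Z(G\setminus\ell)\\
+(1-n)(2+n)\sum_{\ell\,:\,v\in I(\ell)}\lambda^{|\ell|}\,Z\big(G\setminus(\ell\cup I(\ell))\big)\,\Phi_v(I(\ell)),
\end{multline*}
where the sums are over polygons in $G$. For $\alpha\in(\pi/8,\pi/6]$ we have $-2\cos(\alpha t_\ell)\ge2\cos(3\pi/8)>\lambda$. Induction on $|G|$ now shows that $\Phi_v(G)\ge0$, and then
\begin{equation}\label{eq:Phi}
\Phi_v(D)\ge3Z(D\setminus v)+\sum_{\ell\ni v}\lambda^{|\ell|}Z(D\setminus\ell).
\end{equation}
The last sum equals $n^{-1}Z(D)\,\mathbb P_{D,x_n,n}(v\text{ is occupied})$.

Next, apply Lemma \ref{lemma:identity} in $D\setminus v$ to all the legs of $D$, with the same convention for legs at $v$. The paths which end by pointing to $v$ are the reversals of those in $\Phi_v(D)$, and the others are chords. Thus
\[
\Phi_v(D)+|\partial D|\,Z(D)\,\mathbb Q_D(v\text{ is not occupied})=|\partial D|\,Z(D\setminus v)\le|\partial D|\,Z(D).
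\]
Together with \eqref{eq:Phi}, this gives \eqref{eq:occupied}.
\end{proof}

\section{Proof of Theorem \ref{theo:1}: the upper bound}\label{sect:upper}

We start with monotonicity, whose proof works on any graph. The colouring argument is that of Glazman and Manolescu \cite{GM}, who follow Chayes and Machta.

\begin{lemma}\label{lemma:monotone}
If $\mathcal L(\delta,\lambda,n)<\infty$, then $\mathcal L(\delta,\lambda',n')<\infty$ for all $\lambda'\le\lambda$ and $n'\ge n$.
\end{lemma}

\begin{proof}
With $p=\lambda'/\lambda$, we have
\[
(\lambda')^{|\kappa|}=\sum_{S\subset G}p^{|S|}(1-p)^{|G\setminus S|}\,\lambda^{|\kappa|}\mathbf 1_{\kappa\subset S}.
\]
So $\mathbb P_{G,\lambda',n}$ is a mixture of the measures $\mathbb P_{S,\lambda,n}$, and $\mathcal L(\delta,\lambda',n)\le\mathcal L(\delta,\lambda,n)$.

Under $\mathbb P_{G,\lambda',n'}$, colour the loops independently, red with probability $n/n'$ and blue otherwise. Given the blue loops $\kappa_b$, the red ones have law $\mathbb P_{G\setminus\kappa_b,\lambda',n}$. Hence $\mathcal L(\delta,\lambda',n')-1\le\frac{n'}n(\mathcal L(\delta,\lambda',n)-1)$.
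\end{proof}

For a set of vertices $S$, define
\[
\rho_G(S):=\mathbf 1_{S\subset G}\,\lambda^{|S|}\,\frac{Z(G\setminus S)}{Z(G)}.
\]
A polygon $\ell$ is a loop of the configuration with probability $n\rho_G(\ell)$. For disjoint sets,
\begin{equation}\label{eq:chain}
\rho_G(S\cup S')=\rho_G(S)\,\rho_{G\setminus S}(S').
\end{equation}
Given a family $\mathcal F$ of polygons, define $Z^{\mathcal F}$ and $\rho^{\mathcal F}$ in the same way, allowing only loops from $\mathcal F$. Let $G'$ be the random domain obtained from $G$ by deleting the loops which are not in $\mathcal F$. Summing over these loops gives
\begin{equation}\label{eq:condition}
\rho_G(S)=\mathbb E_{G,\lambda,n}\big(\rho^{\mathcal F}_{G'}(S)\big).
\end{equation}

\begin{lemma}\label{lemma:walks}
Suppose that $\lambda\le1$ and $\mathcal L(\delta,\lambda,n)<\infty$. There is $C=C(\delta,\lambda)$ such that, for every domain $G$, vertex $o$ and integer $M$,
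\[
\sum_{\omega\text{ from }o,\ |\omega|=M}\rho_G(\omega)\le Ce^{-\delta M/2}.
\]
\end{lemma}

\begin{proof}
Fix a vertical direction $e\in\mathcal E$. A \emph{bridge} is a walk with one endpoint on its lowest level and the other on its highest level. For $u$ lower than $v$, let $g_\delta=\sum\rho_G(\omega)e^{\delta|\omega|}$, the sum being over bridges from $u$ to $v$. We claim that
\begin{equation}\label{eq:bridge}
g_\delta\le\lambda^{-2}.
\end{equation}
Consider the closed slab between the levels of $u$ and $v$. By \eqref{eq:condition}, with $\mathcal F$ the polygons in the slab, we may assume that $G$ lies in the slab. We may also delete the vertices other than $u,v$ which have only one neighbour in the slab, since no loop or bridge uses them.

Stack $k$ translates of $G$ in a column. Join each copy of $v$ to the next copy of $u$ by the same ascending walk, with $j\in\{1,2\}$ inner vertices. By the deletion above, this creates no other adjacency. Place a horizontal translate of the column far enough away, and join the two columns by a walk above them and a walk below them, again creating no other adjacency. The lengths of these two walks can be chosen independently of $k$.

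In the resulting domain, a loop either lies in one copy of $G$ or crosses all $2k$ copies. Looking at a vertex on one of the joining walks, we obtain
\[
\mathcal L(\delta,\lambda,n)\ge\frac{a\,(\lambda^jg_\delta)^{2k}}{1+a\,(\lambda^jg_0)^{2k}},
\]
with $a>0$ independent of $k$. Since $g_\delta\ge e^\delta g_0$, the right-hand side is unbounded unless $\lambda^jg_\delta\le1$. This proves \eqref{eq:bridge}.

We now use the decomposition of Hammersley and Welsh \cite{HW}. Cut $\omega$ just before its first lowest vertex and reverse the initial part. Each part then starts on its own lowest level. Cut it just after its last highest vertex, cut the remainder just after its last lowest vertex, and so on. This produces disjoint bridges with strictly decreasing spans, so there are at most $C\sqrt M$ bridges in all. Their endpoints can be chosen in at most $(CM)^{C\sqrt M}$ ways. By \eqref{eq:chain} and \eqref{eq:bridge},
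\[
e^{\delta M}\sum_{\omega}\rho_G(\omega)\le(CM)^{C\sqrt M},
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
By Lemma \ref{lemma:monotone}, it suffices to show that $\mathcal L(\delta,x_n,n)=\infty$ for every $\delta>0$. Suppose not, and let $D$ be a large equilateral triangle.

If $n\le1$, take $v$ near the centre of $D$. By Lemma \ref{lemma:occupied}, the sum of $\rho_{D\setminus v}(\gamma)$ over the paths from $v$ to $\partial D$ is at least $3$. This contradicts Lemma \ref{lemma:walks}.

If $n>1$, we argue as in \cite{DGPS} and apply Lemma \ref{lemma:identity} to a leg near the middle of a side. Chords returning to that side have $\cos(\alpha t(\gamma))=\cos3\alpha\le0$. So the sum of $\rho_D(\gamma)$ over the chords reaching the other sides is at least $1$, which again contradicts Lemma \ref{lemma:walks}.
\end{proof}

\section{Proof of Theorem \ref{theo:1}: the lower bound}\label{sect:lower}

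We need three auxiliary lemmas. The first says that $m(\gamma)$ is rarely much smaller than $s|\gamma|$ for a chord $\gamma$. This is where the value of $s$ enters.

\begin{lemma}\label{lemma:chords}
Let $L$ be large and put $\nu=L^{-5/4}$. For every convex domain $D$ of diameter at most $L$,
\[
\sum_{\gamma\text{ chord of }D}x^{|\gamma|}\,e^{\nu(s|\gamma|-m(\gamma))}\le CL .
\]
\end{lemma}

\begin{proof}
We consider the model in $D$ with $n\in(0,\nu]$ and $\lambda=x_n$. Note that $|D|\le CL^2$, $|\partial D|\le CL$ and $\nu^2L^2=L^{-1/2}$. Call a polygon \emph{short} if its length is at most $1/\nu$, and \emph{long} otherwise.

\emph{Step 1: summing over the short loops.}
A short polygon has weight $z_\ell=nx_n^{|\ell|}=nx^{|\ell|}(1+O(\nu|\ell|))$. For $G\subset D$, select the short polygons of $G$ independently, with probabilities $z_\ell/(1+z_\ell)$. The partition function $Z^{\rm short}(G)$ equals $\prod_\ell(1+z_\ell)$ times the probability that the selected polygons are disjoint. They fail to be disjoint with probability at most $\sum_{v}(\sum_{\ell\ni v}z_\ell)^2\le C\nu^2L^2$. Since $\sum_{\ell\subset D}|\ell|x^{|\ell|}\le\Theta|D|$, we obtain
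\begin{equation}\label{eq:short}
\log Z^{\rm short}(G)=n\sum_{\ell\subset G\text{ short}}x^{|\ell|}+O(L^{-1/2}).
\end{equation}

Let $\mathcal A$ be the set of families of disjoint long polygons in $D$, including the empty family. Let $\mathcal B$ be the set of such families together with a chord disjoint from them. For $\xi\in\mathcal A\cup\mathcal B$, let $|\xi|$ be its total length and $j(\xi)$ its number of polygons, and put
\[
X(\xi)=s|\xi|-\sum_{\substack{\ell\subset D\text{ short}\\ \ell\cap\xi\ne\emptyset}}x^{|\ell|},
\qquad w_n(\xi)=n^{j(\xi)}x^{|\xi|}e^{nX(\xi)}.
\]
Let $U(n)\ge1$ and $V(n)$ be the sums of $w_n$ over $\mathcal A$ and $\mathcal B$. Write $\langle\cdot\rangle_{\mathcal A,n}$ and $\langle\cdot\rangle_{\mathcal B,n}$ for the corresponding averages.

By \eqref{eq:short} and the expansion of $x_n$,
\[
n^{j(\xi)}x_n^{|\xi|}Z^{\rm short}(D\setminus\xi)=\big(1+O(L^{-1/2})\big)\,Z^{\rm short}(D)\,w_n(\xi).
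\]
For large $L$, the cosines in \eqref{eq:ward} lie in $[1/3,1]$. Therefore
\begin{equation}\label{eq:UV}
1/C\le V(n)\le CL\,U(n).
\end{equation}
Under $\mathbb Q_D$, a short polygon $\ell$ is a loop with probability at most $z_\ell$, so the expected total length of the short loops is at most $C\nu L^2$. Summing \eqref{eq:occupied} over $v$ thus gives
\begin{equation}\label{eq:means}
\langle|\xi|\rangle_{\mathcal A,n}\le C\nu L\big(\langle|\xi|\rangle_{\mathcal B,n}+\nu L^2\big).
\end{equation}

\emph{Step 2: an exponential moment.} We claim that
\begin{equation}\label{eq:raw}
\sum_{\xi\in\mathcal B}\nu^{j(\xi)}x^{|\xi|}\exp\big(L^{-7/5}|\xi|\big)\le L^C .
\end{equation}
Let $N=\lceil L^{1.35}\rceil$. By Theorem \ref{theo:SAW}(b), the walks in $D$ with a given start and a given length in $[N,2N]$ have mass at most $1/9$. Cutting into blocks of such lengths, we see that the walks in $D$ of length $M\ge N$ have mass at most $|D|\,3^{-\lfloor M/N\rfloor}$. Hence the sum of $x^{|\omega|}\exp(L^{-7/5}|\omega|)$ over the walks in $D$ longer than $L^{7/5}$ is at most $1$. The same then holds for polygons.

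For smaller lengths the exponential factor is at most $e$. So the chord contributes at most $L^C$ to \eqref{eq:raw}, by Theorem \ref{theo:SAW}(a). The long polygons of $D$ have mass at most $\nu\Theta|D|$, so their families contribute a factor of at most $\exp(e\nu^2\Theta|D|+\nu)\le2$. This proves \eqref{eq:raw}.

\emph{Step 3: iteration.} We show that $U(\nu)\le6^{18}$. Suppose not. Since $U$ is continuous and $U(0+)=1$, there is a smallest $n_*\in(0,\nu]$ with $U(n_*)=6^{18}$. By \eqref{eq:UV}, $V\le CL$ on $(0,n_*]$.

Let $U_M(n)$ be the part of $U(n)$ with $|\xi|\le M$. For $n\in(0,n_*]$ and $M\ge1/\nu$, put
\[
\theta=\frac1{2\nu M},\qquad n'=(1-\theta)n,\qquad M'=L^{-1/20}M.
\]
We claim that
\begin{equation}\label{eq:step}
U_{M'}(n')\ge U_M(n)/6 .
\end{equation}
If $|\xi|\le M$, then $\theta j(\xi)\le1/2$ and $\theta nX(\xi)\le s/2$. Hence $w_{n'}(\xi)\ge\frac12e^{-s/2}w_n(\xi)$, and so $U(n')\ge U_M(n)/3$.

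On the other hand, every $\xi$ satisfies $w_{n'}(\xi)\le w_n(\xi)^{1-\theta}(\nu^{j(\xi)}x^{|\xi|})^\theta$. H\"older's inequality and \eqref{eq:raw} give
\[
\sum_{\xi\in\mathcal B}w_{n'}(\xi)\exp\big(\theta L^{-7/5}|\xi|\big)\le V(n)^{1-\theta}L^{C\theta}\le L^C.
\]
Since $V(n')\ge1/C$, Jensen's inequality yields $\langle|\xi|\rangle_{\mathcal B,n'}\le C\nu ML^{7/5}\log L$. By \eqref{eq:means},
\[
\langle|\xi|\rangle_{\mathcal A,n'}\le CML^{-1/10}\log L+CL^{1/2}\le M'/2.
\]
Markov's inequality now gives $U_{M'}(n')\ge U(n')/2$, which proves \eqref{eq:step}.

Apply \eqref{eq:step} seventeen times, starting from $n=n_*$ and $M=L^{41/20}\ge|D|$. We end with $M=L^{6/5}<1/\nu$, for which only the empty family contributes to $U_M$. Thus $1\ge6^{-17}U(n_*)=6$, a contradiction.

It follows from \eqref{eq:UV} that $V(\nu)\le CL$. To conclude, keep only the terms with $j(\xi)=0$, and note that $X(\gamma)\ge s|\gamma|-m(\gamma)$.
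\end{proof}

The second lemma passes from chords to arbitrary walks. Put $K=\lfloor1/n\rfloor$. We divide a walk $\omega$ into disjoint consecutive \emph{blocks} $\beta_1,\beta_2,\dots$ of length $K$, the last one possibly shorter. Below, $C_n$ and $c_n$ are positive constants which depend only on $n$.

\begin{lemma}\label{lemma:pattern}
Let $n$ be small and let $\eta\in[n^{1/100},1]$. For every vertex $o$ and every $M$,
\begin{equation}\label{eq:pattern}
\sum_{\omega\text{ from }o,\ |\omega|=M}x^M\exp\Big(n(s-\eta)M-n\sum_jm(\beta_j)\Big)\le C_ne^{-c_nM}.
\end{equation}
\end{lemma}

\begin{proof}
Define $L$ by $L^{-5/4}=2n$. Call an endpoint of a walk \emph{extreme} if it is a highest vertex of the walk in some direction $e\in\mathcal E$. Let $\mathcal W$ be the set of walks from a given vertex which have two extreme endpoints and diameter at most $L/2$. Call a walk \emph{wide} if its diameter is at least $L/7$.

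\emph{Step 1: the weight of one piece.} Let $\omega\in\mathcal W$ have length at least $4$, and let the endpoint $u$ be highest in direction $e$. Either $u+e$ or $u-e$ is a neighbour of $u$. In the second case, the only vertices of $\omega$ on the level of $u$ are endpoints, and the vertex of $\omega$ next to $u$ is $u-e$. Delete every endpoint for which the second case occurs in some direction. Each endpoint of the remaining walk then falls under the first case.

The remaining walk therefore gives a chord of the smallest convex domain containing it. This domain has diameter at most $L$, and there are at most $CL^6$ possibilities for it. By Lemma \ref{lemma:chords},
\[
\sum_{\omega\in\mathcal W}x^{|\omega|}e^{2n(s|\omega|-m(\omega))}\le CL^7 .
\]
Put $h(\omega)=x^{|\omega|}e^{n(s-\eta)|\omega|-nm(\omega)}$. For $\mathcal W'\subset\mathcal W$, the Cauchy--Schwarz inequality gives
\[
\Big(\sum_{\omega\in\mathcal W'}h(\omega)\Big)^2\le CL^7\sum_{\omega\in\mathcal W'}x^{|\omega|}e^{-2n\eta|\omega|}.
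\]
By Theorem \ref{theo:SAW}(a), the last sum is at most $L^C$. Over the wide walks it is smaller than any power of $L$. Indeed, Theorem \ref{theo:SAW}(b) applies to those of length at most $L^{1.3}$, while the others have $2n\eta|\omega|\ge\eta L^{0.05}\ge L^{0.03}$. So there is a constant $C_1>0$ such that, for small $n$,
\begin{equation}\label{eq:pieces}
\sum_{\omega\in\mathcal W}h(\omega)\le L^{C_1},\qquad\sum_{\omega\in\mathcal W\text{ wide}}h(\omega)\le L^{-4C_1-4}.
\end{equation}

\emph{Step 2: cutting a walk.} We may assume that $M$ is so large that $\omega$ is wide. We cut $\omega$ recursively into pieces, with consecutive pieces sharing an endpoint.

Suppose that some piece has diameter greater than $L/2$. Choose $e\in\mathcal E$ so that the height $f$ along this piece has a minimum at time $p$ and a maximum at time $q>p$, with $f(q)-f(p)\ge L/3$. Let $p'$ be the first time after $p$ at which $f\ge(f(p)+f(q))/2$. Let $r'$ minimise $f$ on $[p',q]$, and let $r$ maximise $f$ on $[p',r']$. Then $r$ also maximises $f$ on $[p,r']$. Cut the piece at $p,r,r',q$, discarding parts which consist of one vertex.

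Each new endpoint is extreme, and old extreme endpoints stay extreme. The parts $[p,r]$ and $[r',q]$ are wide. So the number of pieces increases by at most four, and the number of wide pieces by at least one.

The procedure ends with pieces $\omega_1,\dots,\omega_k$ of diameter at most $L/2$. At least $k/4$ of them are wide, all except possibly the first and the last have two extreme endpoints, and $k\ge M/(CL^2)$.

\emph{Step 3: summation.} We have $\sum_i|\omega_i|=M+k-1$. Each piece consists of whole blocks and at most $2K$ other vertices, so
\[
\sum_im(\omega_i)\le\sum_jm(\beta_j)+2K\Theta k.
\]
As $nK\le1$, the summand in \eqref{eq:pattern} is at most $C^k\prod_ih(\omega_i)$. The first and last pieces contribute at most $C_n$. Summing over which of the other pieces are wide and using \eqref{eq:pieces}, we bound the left-hand side of \eqref{eq:pattern} by
\[
C_n\sum_{k\ge M/(CL^2)}(2C)^kL^{C_1k}L^{-(4C_1+4)(k/4-2)}.
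\]
This is the tail of a geometric series of ratio $2C/L<1$.
\end{proof}

The quantity $\sum_jm(\beta_j)$ includes polygons which leave the domain, and it counts repeatedly those which meet several blocks. The third lemma controls both errors. We first discard a family of polygons of small mass.

Let $R$ be large and put $A=C_0+4$. An \emph{arc} is a walk $\sigma$ with $3\le|\sigma|\le R$. Let $\sigma^\circ$ be its set of inner vertices, and let $g(\sigma)$ be the mass of the walks from its first to its last vertex which avoid $\sigma^\circ$.

\begin{definition}
A polygon is \emph{regular} if its length is at most $R$ and each arc $\sigma$ along it satisfies $g(\sigma)\le R^A$.
\end{definition}

The polygons having $\sigma$ as an arc have mass $x^{|\sigma|-2}g(\sigma)$. The sum of this quantity over the arcs from a given vertex is at most $2R\Theta$. So the sum of $x^{|\sigma|-2}$ over those with $g(\sigma)>R^A$ is at most $2\Theta R^{1-A}$.

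A non-regular polygon of length at most $R$ through a vertex $o$ consists of such an arc, starting within distance $R$ of $o$, and a walk of length at most $R$. By Theorem \ref{theo:SAW}(a), these polygons have mass at most $CR^{3-A+C_0}=C/R$. With Theorem \ref{theo:SAW}(c), this gives
\begin{equation}\label{eq:nonregular}
\sum_{\ell\ni o\text{ not regular}}x^{|\ell|}\le2R^{-1/3}.
\end{equation}

For a walk $\beta$ and a set of vertices $H$, let $b(\beta,H)$ be the mass of the regular polygons which meet both $\beta$ and $H$.

\begin{lemma}\label{lemma:holes}
Let $R$ be large, let $K\ge R$ and put $\tau=R^{-2A-3}$. For every set of vertices $H$ and every vertex $o$,
\[
\sum_{\substack{\beta\text{ from }o,\ |\beta|\le K\\ \beta\cap H=\emptyset}}x^{|\beta|}e^{\tau b(\beta,H)}\le CK^{C_0+1}.
\]
\end{lemma}

\begin{proof}
Put $y=xe^{-1/K}$. For finite sets $H\subset\Lambda$, let $b_{\Lambda,H}(\omega)$ be the mass of the regular polygons in $\Lambda$ which meet $H$ and share an edge with $\omega$. We prove by induction on $|H|$ that, for all $\Lambda\supset H$ and all vertices $o,o'$,
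\begin{equation}\label{eq:induction}
\sum_{\substack{\omega:o\to o'\\ \omega\subset\Lambda\setminus H}}y^{|\omega|}e^{\tau b_{\Lambda,H}(\omega)}\le\sum_{\substack{\omega:o\to o'\\ \omega\subset\Lambda}}y^{|\omega|}.
\end{equation}
For $H=\emptyset$ this is an equality. Assume it for $H$, and write $W(\omega)$ for the summand on the left.

Adding a vertex $v\in\Lambda\setminus H$ to $H$ removes the walks through $v$. It multiplies the other terms by $e^{\tau d(\omega)}\le1+2\tau d(\omega)$, where $d(\omega)\le\Theta$ is the mass of the regular polygons $\ell\subset\Lambda\setminus H$ which contain $v$ and share an edge with $\omega$. So it suffices to show that
\begin{equation}\label{eq:reroute}
2\tau\sum_{\omega\not\ni v}W(\omega)\,d(\omega)\le\sum_{\omega'\ni v}W(\omega').
\end{equation}

Given such a pair $(\omega,\ell)$, follow $\ell$ from $v$ in both directions until it meets $\omega$. This gives an arc $\sigma$ with two distinct endpoints on $\omega$. Let $\sigma'$ be the other part of $\ell$ between these endpoints, and let $\omega''$ be the part of $\omega$ between them. Replacing $\omega''$ by $\sigma$ turns $\omega$ into a walk $\omega'\subset\Lambda\setminus H$ through $v$. The pair $(\omega,\ell)$ is determined by $(\omega',\sigma,\sigma',\omega'')$, and
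\[
y^{|\omega|}x^{|\ell|}=x^{-2}(x/y)^{|\sigma|}\,y^{|\omega'|}y^{|\omega''|}x^{|\sigma'|},\qquad (x/y)^{|\sigma|}\le e.
\]
Since $\mathbb H$ has degree three, a polygon meeting $\sigma^\circ$ shares an edge with $\omega'$. Therefore
\[
b_{\Lambda,H}(\omega)\le b_{\Lambda,H}(\omega')+b_{\Lambda\setminus\sigma^\circ,H}(\omega'').
\]

Given $\omega'$, there are at most $R^2$ choices of $\sigma$. The sum of $x^{|\sigma'|}$ is at most $g(\sigma)\le R^A$. By the induction hypothesis in $\Lambda\setminus\sigma^\circ$, the sum of $y^{|\omega''|}\exp(\tau b_{\Lambda\setminus\sigma^\circ,H}(\omega''))$ is also at most $g(\sigma)$. So the left-hand side of \eqref{eq:reroute} is at most $2ex^{-2}\tau R^{2A+2}$ times the right-hand side. This factor is less than one for large $R$, and \eqref{eq:induction} follows.

For an arbitrary $H$, apply \eqref{eq:induction} to $H\cap\Lambda$, sum over $o'$ and let $\Lambda$ increase to $\mathbb H$. A polygon which meets a walk without sharing an edge contains one of its endpoints, so such polygons have mass at most $2\Theta$. Also, $x^{|\beta|}\le e\,y^{|\beta|}$ when $|\beta|\le K$. The sum in the lemma is thus at most $e^{1+2\tau\Theta}\sum_{\omega\text{ from }o}y^{|\omega|}$, which is at most $CK^{C_0+1}$ by Theorem \ref{theo:SAW}(a).
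\end{proof}

We now have all that is needed for the lower bound.

\begin{proof}[Proof of \eqref{eq:lower}]
Let $n$ be small, and put
\[
\varepsilon=\frac1{4A+40},\qquad R=n^{-\varepsilon},\qquad\eta=2R^{-1/3},\qquad\lambda=x\,e^{(s-4\eta)n}.
\]
Then $\lambda\ge x$, $\eta\in[n^{1/100},1]$, $K=\lfloor1/n\rfloor\ge R$ and $\tau\eta\ge\sqrt n$. Let $\mathcal F$ be the family of regular polygons. We will show that, for every domain $G$, vertex $o$ and integer $M$,
\begin{equation}\label{eq:goal}
\sum_{\omega\text{ from }o,\ |\omega|=M}\rho^{\mathcal F}_G(\omega)\le C_ne^{-c_nM}.
\end{equation}

For every domain $G$ and every $v\in G$,
\[
\frac{Z^{\mathcal F}(G)}{Z^{\mathcal F}(G\setminus v)}=1+n\sum_{\ell\in\mathcal F\,:\,v\in\ell\subset G}\lambda^{|\ell|}\,\frac{Z^{\mathcal F}(G\setminus\ell)}{Z^{\mathcal F}(G\setminus v)}.
\]
Since $x^{|\ell|}\le\lambda^{|\ell|}\le2x^{|\ell|}$, this is at most $1+2n\Theta$. Applying that bound to the vertices of $\ell$ in turn shows that each ratio in the sum is at least $1-2n\Theta R$. Hence the logarithm of the left-hand side is at least $n\sum_\ell x^{|\ell|}-Cn^2R$. Moreover, $CnR\le\eta$ for small $n$.

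Let $m_G(\omega)$ be the mass of the regular polygons in $G$ which meet $\omega$. Removing the vertices of $\omega\subset G$ one at a time, we obtain
\begin{equation}\label{eq:cost}
\rho^{\mathcal F}_G(\omega)\le x^M\exp\big(n(s-3\eta)M-n\,m_G(\omega)\big).
\end{equation}

Let $\beta_j$ be the blocks of $\omega$, and define
\[
H_j=(\mathbb H\setminus G)\cup\beta_1\cup\dots\cup\beta_{j-1},\qquad\Delta(\omega)=\sum_jb(\beta_j,H_j).
\]
A polygon which meets $\beta_j$ but not $H_j$ lies in $G$, and $\beta_j$ is the first block that it meets. With \eqref{eq:nonregular}, this gives
\begin{equation}\label{eq:blocks}
m_G(\omega)\ge\sum_jm(\beta_j)-\eta M-\Delta(\omega).
\end{equation}

We split the sum in \eqref{eq:goal} into two terms. If $\Delta(\omega)\le\eta M$, then \eqref{eq:cost} and \eqref{eq:blocks} bound $\rho^{\mathcal F}_G(\omega)$ by the summand in \eqref{eq:pattern}. By Lemma \ref{lemma:pattern}, these walks contribute at most $C_ne^{-c_nM}$.

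For the other walks we use $\rho^{\mathcal F}_G(\omega)\le x^Me^{snM}$, and apply Lemma \ref{lemma:holes} to each block, starting from the last. Their contribution is at most
\[
e^{(sn-\tau\eta)M}\sum_{\substack{\omega\subset G\text{ from }o\\ |\omega|=M}}x^Me^{\tau\Delta(\omega)}
\le e^{(sn-\sqrt n)M}\big(CK^{C_0+1}\big)^{M/K+1}\le C_ne^{-\sqrt nM/2},
\]
because $K^{-1}\log K=o(\sqrt n)$. This proves \eqref{eq:goal}.

A loop through $o$ of length $M$ becomes a walk from $o$ of length $M$ when an edge at $o$ is removed. So \eqref{eq:condition} and \eqref{eq:goal} give $\mathbb P_{G,\lambda,n}(|\mathcal P_o|=M)\le C_ne^{-c_nM}$, uniformly in $G$ and $o$. Consequently,
\[
\lambda_c(n)\ge x\,e^{(s-4\eta)n}\ge x_n-Cn^{1+\varepsilon/3}.
\]
This gives \eqref{eq:lower} with $c=\varepsilon/4$, and completes the proof of Theorem \ref{theo:1}.
\end{proof}

\end{document}
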